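\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{times}
\usepackage{a4wide}

\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \PP {\mathbb P}
\def \eps {\varepsilon}
\def \vphi {\varphi}
\def \cD {\mathcal D}
\def \cF {\mathcal F}
\def \cG {\mathcal G}
\def \cI {\mathcal I}
\def \cK {\mathcal K}
\def \cN {\mathcal N}
\def \sM {\mathsf M}
\def \Ent {\mathrm{Ent}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Needle decompositions without the non-branching assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Klartag's localization theorem is extended to all metric measure spaces of class $CD(\kappa,N)$
with $2 \leq N \leq \infty$. Geodesics may branch, the space need not be locally compact, and no moment
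condition is imposed on the function being localized. In this generality the needles are allowed to overlap.
For essentially non-branching spaces with $N = \infty$, among them the $RCD(\kappa,\infty)$ spaces, we obtain a partition.
The sharp isoperimetric inequalities of L\'evy-Gromov, Bakry-Ledoux and E. Milman follow with no non-branching hypothesis.
The needles are constructed from an equilibrium in a congested network.
\end{abstract}

\tableofcontents

\section{Introduction}

To {\it localize} a function $f$ of mean zero is to write the underlying measure as a mixture of one-dimensional
measures, called needles, each of which inherits a curvature bound and gives $f$ mean zero.
An inequality with one linear constraint then has to be verified only on the line.
In Euclidean space and on the sphere, needles are produced by repeated bisection, as in
Payne and Weinberger \cite{PW}, Gromov and Milman \cite{GM} and Lov\'asz and Simonovits \cite{LS}.
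Klartag \cite{K} showed that on a weighted Riemannian manifold of class $CD(\kappa,N)$ one may use instead
the rays of the Monge transport between the negative and positive parts of $f$, provided that these have a finite first moment.
His theorem was extended to Finsler manifolds by Ohta \cite{O2}, and to Lagrangians by Assouline \cite{A} and Assouline and Manini \cite{AM}.

\medskip
The result closest to ours is that of Cavalletti and Mondino \cite{CM}. They proved the theorem for metric measure spaces satisfying
the curvature-dimension condition of Lott and Villani \cite{LV} and Sturm \cite{S}, under two further assumptions:
the space is essentially non-branching, and $N$ is finite. The first assumption is a real restriction, see Ohta \cite{O1}, and
it is not preserved under limits. The sharp inequalities derived from localization have inherited it; for a recent account see Fathi and Violo \cite{FV}.
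As for the second, localization in $RCD(\kappa,\infty)$ spaces appears as a hypothesis in Bertrand and Fathi \cite{BF}.
We remove both assumptions, together with the moment condition.

\medskip
Throughout, $(X,d)$ is a complete separable metric space and $\mu$ is a Borel measure of full support that is finite on bounded sets.
Put $\sigma^{(t)}_{\lambda}(r) = \sin(tr\sqrt{\lambda}) / \sin(r \sqrt{\lambda})$, read as $t$ when $\lambda r^2 = 0$,
as a ratio of hyperbolic sines when $\lambda < 0$, and as $+\infty$ when $\lambda r^2 \geq \pi^2$.
For $1 < N < \infty$, the reduced condition $CD^*(\kappa,N)$ of Bacher and Sturm \cite{BS} requires that any two
probability measures $\rho_0 \mu, \rho_1 \mu$ of bounded support admit a $W_2$-geodesic $(\rho_t \mu)_{0 \leq t \leq 1}$ and a $W_2$-optimal coupling $\pi$ with
\begin{equation} \label{cd}
\int \rho_t^{1 - 1/N'} d\mu \geq \int \left[ \sigma^{(1-t)}_{\kappa/N'}(d(x,y)) \rho_0(x)^{-1/N'} + \sigma^{(t)}_{\kappa/N'}(d(x,y)) \rho_1(y)^{-1/N'} \right] d\pi(x,y)
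\end{equation}
for all $t$ and all $N' \geq N$. It is implied by Sturm's $CD(\kappa,N)$. Write $\Ent(\rho) = \int \rho \log \rho \, d\mu$.
Letting $N' \to \infty$ shows that when $\rho_0$ and $\rho_1$ have finite entropy, the same geodesic satisfies
\begin{equation} \label{cdinf}
\Ent(\rho_t) \leq (1-t) \Ent(\rho_0) + t \, \Ent(\rho_1) - \frac{\kappa}{2} t(1-t) W_2^2(\rho_0 \mu, \rho_1 \mu).
\end{equation}
The existence of a geodesic satisfying (\ref{cdinf}) is the condition $CD(\kappa,\infty)$, which we also denote by $CD^*(\kappa,\infty)$.

\begin{definition}
A ``needle'' is the push-forward of a measure $e^{-\Psi(t)} dt$ on a non-empty open interval $I \subseteq \RR$ under a distance-preserving map $\gamma: I \to X$.
It is a ``$CD(\kappa,N)$-affine needle'' if $\Psi$ is smooth and
\begin{equation} \label{affine}
\Psi'' = \kappa + \frac{(\Psi')^2}{N-1},
\end{equation}
the last term being absent when $N = \infty$. It is a ``$CD(\kappa,\infty)$-needle'' if $\Psi(t) - \kappa t^2/2$ is convex.
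The needle ``follows'' a function $u: X \to \RR$ if we may choose $\gamma$ so that $u(\gamma(t)) = t$ on $I$.
\end{definition}

The $CD(\kappa,N)$-needles of \cite{K} are defined by the inequality ``$\geq$'' in (\ref{affine}), so the affine needles are among them.
A {\it point mass} is a positive multiple of a Dirac measure.

\begin{theorem}[``Localization theorem''] \label{main}
Let $\kappa \in \RR$ and $N \in [2,\infty]$, and let $(X,d,\mu)$ satisfy $CD^*(\kappa,N)$. Let $f: X \to \RR$ be a $\mu$-integrable Borel function with $\int f d\mu = 0$.
Then there exist a $1$-Lipschitz function $u: X \to \RR$ and a probability measure $Q$ on the space of measures on $X$ such that:
\begin{enumerate}
\item[(i)] $\mu(E) = \int \nu(E) \, dQ(\nu)$ for every Borel set $E \subseteq X$.
\item[(ii)] $Q$-almost every $\nu$ is either a point mass or a $CD(\kappa,N)$-affine needle following $u$.
\item[(iii)] $Q$-almost every $\nu$ satisfies $\int f d\nu = 0$, and $\int_{\{ u \geq t \}} f d\nu \geq 0$ for all $t \in \RR$.
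\end{enumerate}
\end{theorem}

We do not claim that these needles are disjoint. Disjointness is not needed for integrating one-dimensional inequalities, and
in Section \ref{applications} we deduce the sharp isoperimetric and Poincar\'e inequalities for all of the above spaces.
When $X$ is an interval, the theorem gives the decomposition into affine needles conjectured in \cite[Section 6]{K}, for dimension parameters in $[2,\infty]$.

\medskip
By a geodesic we mean a minimizing curve of constant speed. A random geodesic $\Gamma: [0,1] \to X$ is {\it optimal} if $(\Gamma_0,\Gamma_1)$ is a $W_2$-optimal coupling.
The space is {\it essentially non-branching} if every optimal random geodesic whose two endpoints have densities takes its values almost surely in a set of geodesics
no two of which agree on an initial interval. Rajala and Sturm \cite{RS} proved that $RCD(\kappa,\infty)$ spaces have this property.
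For such spaces we recover the partition, which for finite $N$ is the result of \cite{CM}.

\begin{theorem}[``Partition into needles in infinite dimension''] \label{main2}
Let $(X,d,\mu)$ be an essentially non-branching space of class $CD(\kappa,\infty)$, and let $f$ be as in Theorem \ref{main}.
Then there exist a $1$-Lipschitz function $u$, a partition $\Omega$ of $X$ and a disintegration $\mu = \int_{\Omega} \mu_{\cI} \, dq(\cI)$ with the following properties.
For $q$-almost every $\cI$ we have $\int f d\mu_{\cI} = 0$, and either $\cI$ is a singleton carrying $\mu_{\cI}$, or
$\mu_{\cI}$ is a $CD(\kappa,\infty)$-needle following $u$ whose geodesic has image $\cI$.
\end{theorem}

The proofs in \cite{K} and \cite{CM} first foliate the space by transport rays and then study the conditional measures.
When geodesics branch there is no such foliation. In infinite dimension the foliation may exist and carry no needles: for a non-degenerate Gaussian measure on $\ell^2$,
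the law of large numbers provides a set of full measure that meets each ray of $u(x) = |x|$ at most once.

\medskip
We therefore proceed in the opposite direction, and pack into $\mu$ discrete needles that are already balanced and already have the right shape.
Each needle earns a fixed reward and pays tolls in the places that are overfilled. Brouwer's theorem gives an equilibrium.
The curvature condition forces the tolls to be small, as otherwise the needles passing through the most expensive region could be rerouted more cheaply.
Once the tolls are small, the reward forces the needles to fill the set $\{ f \neq 0 \}$.
The notion of equilibrium is Wardrop's \cite{W}, and its construction by a fixed point is standard in traffic theory, see Aashtiani and Magnanti \cite{AaM}.
The idea of selecting a good geodesic in a branching space by an auxiliary optimization is due to Rajala \cite{R}. The observation that suitable transports along a Lipschitz function
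are $W_2$-optimal comes from Cavalletti \cite{C}.

\medskip
Section \ref{sec_approx} reduces Theorem \ref{main} to an approximate statement. Section \ref{sec_eq} constructs the equilibrium and settles the case $N = \infty$.
Section \ref{sec_finite} treats finite $N$, and Section \ref{sec_partition} proves Theorem \ref{main2}.

\medskip
We use the standard facts that $X$ is a length space \cite{S}, that its closed balls are compact when $N < \infty$ \cite{BS}, and that
every $W_2$-geodesic consists of the laws of an optimal random geodesic \cite{L}. Couplings with a common marginal are glued without comment.
Densities are taken with respect to $\mu$, and $\Ent(x)$ is the entropy of the density of a random point $x$. We write $t_{\pm} = \max \{ \pm t, 0 \}$ for positive and negative parts,
and $\cos(it) = \cosh t$.

\section{Approximate decompositions} \label{sec_approx}

\subsection{Guiding functions}

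For a $1$-Lipschitz function $u$, the {\it defect} of a pair of points is
$$ \Delta(x,y) = d(x,y) - u(y) + u(x) \geq 0. $$
The defect satisfies the triangle inequality and is additive along geodesics. Consequently, any geodesic $\Gamma$ satisfies
\begin{equation} \label{linear}
| u(\Gamma_t) - (1-t) u(\Gamma_0) - t u(\Gamma_1) | \leq \Delta(\Gamma_0,\Gamma_1) \qquad \qquad (0 \leq t \leq 1).
\end{equation}
We say that $u$ {\it guides} $f$ if there is a measure $\pi$ on $X \times X$ with marginals $f_- \mu$ and $f_+ \mu$ that is concentrated on $\{ \Delta = 0 \}$.

\begin{lemma} Every $f \in L^1(\mu)$ of mean zero has a guiding function. \label{guide}
\end{lemma}

\begin{proof} Let $f_i \to f$ in $L^1(\mu)$, where $f_i$ has bounded support and mean zero. By Kantorovich duality, $f_i$ is guided by some $u_i$, with a coupling $\pi_i$ and defect $\Delta_i$.
Normalize the $u_i$ to vanish at a fixed point. Along a subsequence, $u_i \to u$ on a countable dense set, hence uniformly on compact sets.
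The $\pi_i$ are tight because their marginals converge, so we may assume that $\pi_i \to \pi$ weakly. Then
$\int \min \{ 1, \Delta \} d\pi = \lim \int \min \{ 1, \Delta_i \} d\pi_i = 0$.
\end{proof}

We shall prove Theorem \ref{main} with $u$ being {\it any} function that guides $f$. From now on $u$ is fixed.

\subsection{Passing to the limit}

\begin{definition} Let $\eta > 0$. A non-zero finite measure $\nu$ is an ``$\eta$-needle'' if $d(x,y) \leq |u(x) - u(y)| + \eta$ on its support, and
the push-forward $u_* \nu$ is obtained from a measure
$$ \delta \sum_{t \in T} e^{-\Psi(t)} \, \mathrm{Dirac}_t $$
by moving mass a distance of at most $\eta$. Here $T$ is a finite arithmetic progression of step $\delta \leq \eta$, and on its convex hull $\Psi$ solves (\ref{affine})
with parameters $\kappa' \in [\kappa - \eta, \kappa]$ and $N' \in [N, N + \eta]$.

\smallskip
An ``$\eta$-decomposition'' of $f$ is a measure $Q$, carried by the point masses and by finitely many $\eta$-needles, such that $\int \nu \, dQ = \omega \mu$ with
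$\int |\omega - 1| d\mu \leq \eta$, and
\begin{equation} \label{forward}
\int \Big( \int \psi(u) f \, d\nu \Big)_- dQ(\nu) \leq \eta \qquad \text{for every non-decreasing } \psi: \RR \to [-1,1].
\end{equation}
\end{definition}

Note that point masses are $\eta$-needles. The next two sections are devoted to the following statement.

\begin{proposition} \label{approx}
Assume $CD^*(\kappa,N)$ with $2 < N \leq \infty$. If $f$ is bounded, has bounded support and is guided by $u$, then it has an $\eta$-decomposition for every $\eta > 0$.
\end{proposition}

The same then holds for $N = 2$, since $CD^*(\kappa,2)$ implies $CD^*(\kappa, 2 + \eta/2)$.

\begin{lemma} \label{limit}
Let $\nu_i$ be $\eta_i$-needles with $\eta_i \to 0$. Suppose that $\nu_i \to \nu \neq 0$ against bounded continuous functions of bounded support, where $\nu$ is finite on bounded sets.
Then $\nu$ is a point mass or a $CD(\kappa,N)$-affine needle following $u$.
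\end{lemma}

\begin{proof} Each point in the support of $\nu$ is a limit of points in the supports of the $\nu_i$. Hence $u$ is an isometry on the support of $\nu$.
For the same reason, the parts of the supports of the $\nu_i$ on which $|u| \leq R$ stay in a bounded set, so $u_* \nu_i \to u_* \nu$ vaguely. It remains to identify $u_* \nu$
when its support contains two points $s < t$. Along a subsequence, the convex hulls of the progressions converge to an interval $I \supseteq (s,t)$.

If $N < \infty$, the function $\ell_i = e^{-\Psi_i/(N_i - 1)}$ solves $\ell_i'' + \kappa_i \ell_i/(N_i - 1) = 0$. The Riemann sums of $\ell_i^{N_i - 1}$ over a compact subinterval of $(s,t)$ are bounded,
and therefore so are the initial data of $\ell_i$ at a point of that subinterval. If $N = \infty$, then $\Psi_i(r) = \kappa_i r^2/2 + a_i r + b_i$. The sequence $a_i$ is bounded, since otherwise the mass near $s$ or near $t$
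would be negligible compared with the mass near $(s+t)/2$. Then $b_i$ is bounded as well. In both cases a subsequence of the solutions converges locally uniformly on $\RR$.
Thus $u_* \nu = e^{-\Psi} 1_I \, dr$, where $\Psi$ solves (\ref{affine}) in the interior of $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, given Proposition \ref{approx} for the same $N$]
Let $E_i$ be the part of $\{ |f| \leq i \}$ within distance $i$ of a fixed point. Restrict $\pi$ to $E_i \times E_i$, and let $f_i \mu$ be the second marginal minus the first.
Then $f_i$ is bounded, has bounded support, is guided by $u$, and tends to $f$ in $L^1(\mu)$. Let $Q_i$ be an $\eta_i$-decomposition of $f_i$, where $\eta_i (1 + \| f_i \|_{\infty}) \to 0$.

Fix a bounded continuous function $\xi > 0$, bounded below on bounded sets, with $\int \xi d\mu = 1$. Rescale each $\nu$ so that $\int \xi d\nu = 1$, adjusting $Q_i$ accordingly,
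and identify $\nu$ with the probability measure $\xi \nu$. The $Q_i$ become finite measures on the Polish space of probability measures on $X$. Their barycenters $\xi \omega_i \mu$ converge
to $\xi \mu$ in total variation, so the $Q_i$ are tight. A weak limit point $Q$ satisfies (i), and it satisfies (ii) by Lemma \ref{limit}.

Let $\psi$ in (\ref{forward}) be continuous, and let $g$ be a bounded continuous function of bounded support. The functional $\nu \mapsto (\int \psi(u) g \, d\nu)_-$ is bounded and continuous,
and its $Q_i$-integral is at most $\eta_i + \int |g - f_i| \omega_i d\mu$. In the limit, using (i),
$$ \int \Big( \int \psi(u) f \, d\nu \Big)_- dQ(\nu) \leq 2 \int |g - f| d\mu. $$
The right-hand side can be made arbitrarily small. Taking $\psi = \pm 1$ and a countable family of functions approximating the indicators of half-lines, we obtain (iii).
\end{proof}

\section{An equilibrium of discrete needles} \label{sec_eq}

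Let $f$ be as in Proposition \ref{approx}. We may assume that $|f| \leq 1$ and that $f$ vanishes outside a ball $B_0$ of radius $R_0 \geq 1$.
Let $B$ be the concentric closed ball of radius $30 R_0$. It will contain all the chains and competitors constructed below. When $N < \infty$ we write $n = N - 1 > 1$.

The parameters are chosen in the following order. First we fix $\eta \in (0,1)$. Then we take the step $\delta > 0$ sufficiently small, and set
$$ \kappa' = \kappa - \eta, \qquad \tau = \eta \delta^2 / 10. $$
Last, the mesh $w$ tends to zero through values for which $\delta/w$ is an integer. The symbols $o(\cdot)$ and $O(\cdot)$ refer to this last limit.

\subsection{Chains and their profiles}

Let $a(x) = \lfloor u(x)/w \rfloor$. The level sets of $a$ are called {\it slabs}. Choose finitely many disjoint Borel subsets of $B$ of positive measure, the {\it cells},
which cover $B$ up to a {\it remainder} of measure at most $w$. We require that each cell lie in a slab, have diameter at most $w^2$, and that $f$ oscillate on it by at most $w$.
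Let $V$ contain one point from each cell, and let $[x]$ be the cell of $x \in V$. Functions on $V$ are extended to be constant on cells.
Let $\bar{f}$ equal the average of $f$ on each cell, and zero elsewhere.

The {\it cost} of a step is defined by
\begin{align}
c(x,y) & = \delta^{-3/2} \Big[ \Delta(x,y) + \frac{(d(x,y) - \delta)^2}{2 \delta} \Big] \nonumber \\
& = \delta^{-3/2} \Big[ \frac{d^2(x,y)}{2 \delta} + \frac{\delta}{2} - u(y) + u(x) \Big] && (N = \infty), \label{cost1} \\
c(x,y) & = \begin{cases} w^{-3/2} \Delta(x,y) & \text{if } a(y) = a(x) + \delta/w \\ +\infty & \text{otherwise} \end{cases} && (N < \infty). \label{cost2}
\end{align}
In both cases, moving $x$ and $y$ within their cells changes a finite cost by $o(1)$, uniformly.

A {\it chain} is a sequence $v = (v_0,\ldots,v_k)$ in $V$ with $\bar{f}(v_0) < 0 < \bar{f}(v_k)$ and $c(v) := \sum_j c(v_{j-1},v_j) \leq 1$.
The function $u$ increases by at least $\delta/2$ at each step. Hence $k \leq 6R_0/\delta$, and there are finitely many chains. For small $\delta$ and $w$, any points $x_j \in [v_j]$ satisfy
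\begin{equation} \label{straight}
\Delta(x_i,x_j) \leq \eta, \qquad |u(x_j) - u(x_i) - (j-i) \delta| \leq \eta \qquad \qquad (i \leq j).
\end{equation}
This is clear for the cost (\ref{cost2}). For (\ref{cost1}), use the Cauchy-Schwarz bound $\sum_j |d(v_{j-1},v_j) - \delta| \leq (2k \delta^{5/2})^{1/2}$.

Next we distribute mass along each chain. Define
\begin{align*}
& \sM(s,t) = \sqrt{st}, && \Lambda = e^{\kappa \delta^2/2}, && \Lambda' = e^{\kappa' \delta^2/2} && (N = \infty), \\
& \sM(s,t) = \Big( \frac{s^{1/n} + t^{1/n}}{2} \Big)^n, && \Lambda = \cos^{-N} \big( \delta \sqrt{\kappa/N} \big), && \Lambda' = \cos^{-n} \big( \delta \sqrt{\kappa'/n} \big) && (N < \infty).
\end{align*}
Up to terms of order $\delta^4$ we have $\log (\Lambda/\Lambda') = 5 \tau$. Thus $\Lambda \geq e^{4 \tau} \Lambda'$ and $\Lambda' \geq 1/2$ for small $\delta$. Consider the inequalities
\begin{equation} \label{sub}
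g_j \leq \Lambda' \, \sM(g_{j-1}, g_{j+1}) \qquad \qquad (0 < j < k).
\end{equation}
A positive sequence gives equality throughout precisely when it consists of the values, at spacing $\delta$, of a $CD(\kappa',N)$-affine density.
Observe that (\ref{sub}) is a {\it convexity} condition. It will be played against the concavity that comes from the curvature.

\begin{lemma} \label{profile}
Let $f_0,\ldots,f_k \in \RR$ with $f_0 < 0 < f_k$. Then there is a probability vector $(g_0,\ldots,g_k)$ satisfying (\ref{sub}) such that, with $F_j = -\sum_{i \leq j} g_i f_i$,
\begin{enumerate}
\item[(i)] $F_j \geq 0$ for all $j$.
\item[(ii)] If $0 < j < k$ and $F_{j-1} > 0$, then $g_{j+1}$ is the least non-negative number satisfying the $j^{th}$ inequality in (\ref{sub}).
\item[(iii)] $F_k = 0$.
\end{enumerate}
\end{lemma}

\begin{proof} Let $\cG$ be the cone of non-zero, non-negative vectors satisfying (\ref{sub}), (i) and (ii). We first find a non-empty compact subset $\cG_0 \subseteq \cG$.

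If $N < \infty$, then $\cG \cup \{ 0 \}$ is closed and $(1,0,\ldots,0) \in \cG$. Let $j_0$ be the latest position at which a vector in $\cG$ has its first non-zero entry, and
let $\cG_0$ consist of the vectors in $\cG$ whose first non-zero entry is $g_{j_0} = 1$. This set is bounded, since an unbounded sequence would yield, after normalization, a limit in $\cG$ that starts later.

If $N = \infty$, let $\cG_0$ consist of the vectors in $\cG$ with $g_0 = 1$ and $g_1 \geq \eps$. For small $\eps > 0$ it contains the vector with $g_1 = \eps$ and equality in (\ref{sub}).
By (\ref{sub}), the vectors in $\cG_0$ have entries bounded away from zero and satisfy $g_j \leq C g_k^{j/k}$. Since $F_k \geq 0$ and $f_k > 0$, they are bounded.

Let $g$ be the lexicographically largest vector in $\cG_0$, and suppose that $F_k > 0$. Put $F_{-1} = 0$, and let $i$ be the last index with $F_i = 0$.
Then $g_{i+1} f_{i+1} < 0$, so $g_{i+1} > 0$ and $i + 1 < k$. Increase $g_{i+2}$ slightly and recompute the later entries by rule (ii). They change continuously, so $F_j$ remains positive for $j > i$.
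As $F_i = 0$, rule (ii) does not constrain $g_{i+2}$. The new vector lies in $\cG_0$ and is larger, a contradiction. Hence $F_k = 0$, and we normalize $g$.
\end{proof}

Cut $\{ 0,\ldots,k \}$ after each index $j$ with $F_j = 0$, and call the parts {\it blocks}. In a block with at least two elements, the first and last entries of $g$ are positive.
So are the others, since by (ii) a zero would propagate to the end of the block. Hence (\ref{sub}) is an equality inside each block. Summation by parts shows that for each block $J$,
\begin{equation} \label{abel}
\sum_{j \in J} g_j f_j \psi_j \geq 0 \qquad \qquad \text{whenever } \psi_j \text{ is non-decreasing in } j.
\end{equation}

For a chain $v$, let $g^v$ be the vector given by Lemma \ref{profile} for $f_j = \bar{f}(v_j)$. Its {\it profile} is $h^v = g^v + \eta g^*$, where $g^*$ is the probability vector proportional to $(2^{j^2})_j$.
The vector $g^*$ satisfies (\ref{sub}) and $\sM$ is superadditive. Therefore
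\begin{equation} \label{hsub}
h^v_j \leq \Lambda' \, \sM(h^v_{j-1}, h^v_{j+1}) \qquad \text{and} \qquad h^v_i \geq 2 \beta h^v_j
\end{equation}
for all relevant $i$ and $j$, where $\beta \in (0,1/2)$ depends only on $\eta$, $\delta$ and $R_0$.

\subsection{Tolls}

Given non-negative amounts $q = (q_v)$ of the various chains, define the {\it load} by
$$ \omega(x) = \frac{1}{\mu([x])} \sum_{v,j \, : \, v_j = x} q_v h^v_j \qquad \qquad (x \in V). $$
At each of its two endpoints a chain pays the toll $p_0 = (\log \omega)_+ / \tau$. At each of its vertices it also pays a toll $p(x) \geq 0$, to be specified later. For now
we only require that $p(x)$ be a continuous function of $\omega(x)$, possibly depending on $x$, which vanishes when $\omega(x) \leq e^{\tau}$. The total price of a chain is
$$ \mathrm{Price}_q(v) = c(v) + p_0(v_0) + p_0(v_k) + \sum_{j=0}^k p(v_j). $$

\begin{lemma} There exists $q$ such that $\mathrm{Price}_q(v) \geq 1$ for every chain, with equality whenever $q_v > 0$.
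\end{lemma}

\begin{proof} Choose $K$ so large that $q_v = K$ forces $p_0(v_0) > 1$. The map
$$ q_v \mapsto \min \{ K, (q_v + 1 - \mathrm{Price}_q(v))_+ \} $$
sends the cube $\{ 0 \leq q_v \leq K \}$ continuously to itself. At a fixed point no coordinate equals $K$, and the conclusion follows.
\end{proof}

We fix such an equilibrium, and call a chain {\it used} if $q_v > 0$. Then $p \leq 1$ on $V$. At the endpoints of used chains $p_0 \leq 1$, and hence $p = 0$.

Let $\phi(x)$ be the least price of arriving at $x \in V$, truncated at $1$. That is, $\phi(x)$ is the minimum of $1$ and of the numbers $p_0(v_0) + c(v) + \sum_{j < k} p(v_j)$, over all sequences $(v_0,\ldots,v_k)$ in $V$
with $k \geq 0$, $\bar{f}(v_0) < 0$ and $v_k = x$. Off the cells we put $\omega = \phi = 0$ and $p = 1$. Then $0 \leq \phi \leq 1$ and, uniformly,
\begin{equation} \label{pot}
\phi(y) \leq \phi(x) + p(x) + c(x,y) + o(1) \qquad \qquad (x,y \in B).
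\end{equation}
No chain has price below $1$, so every initial segment of a used chain is a cheapest way of arriving at its end. Thus along a used chain,
\begin{equation} \label{poteq}
\phi(v_{j+1}) = \phi(v_j) + p(v_j) + c(v_j,v_{j+1}).
\end{equation}
Both tolls vanish where $\omega \leq 1$. Consequently,
\begin{equation} \label{ends}
\phi = 0 \ \text{ on } \{ \bar{f} < 0, \, \omega \leq 1 \}, \qquad \qquad \phi = 1 \ \text{ on } \{ \bar{f} > 0, \, \omega \leq 1 \}.
\end{equation}

\begin{lemma} \label{fill}
Suppose that $w, \delta \leq \eta$ and
\begin{equation} \label{goal}
\int (\omega - 1)_+ \, d\mu \leq \eta, \qquad \qquad \int \phi f \, d\mu \leq \eta.
\end{equation}
Then $f$ has a $C \eta$-decomposition, where $C$ depends only on $\mu(B)$.
\end{lemma}

\begin{proof} Let $\omega' \leq \omega$ be the load computed with $g^v$ in place of $h^v$. Then $\int (\omega - \omega') d\mu \leq \eta \int \omega \, d\mu \leq C \eta$.
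Lemma \ref{profile}(iii) gives $\int \bar{f} \omega' d\mu = 0$. By (\ref{poteq}) the function $\phi$ is non-decreasing along used chains, so (\ref{abel}) gives $\int \phi \bar{f} \omega' d\mu \geq 0$.
Also $\int \phi \bar{f} d\mu = \int \phi f d\mu$ and $\int |f - \bar{f}| d\mu \leq C \eta$. Hence
$$ \int \phi \bar{f} (1 - \omega) \, d\mu \leq C \eta, \qquad \qquad \Big| \int \bar{f} (1 - \omega) \, d\mu \Big| \leq C \eta. $$
By (\ref{ends}) and (\ref{goal}), the first inequality yields $\int \bar{f}_+ (1 - \omega)_+ d\mu \leq C \eta$. The second then yields the same bound for $\bar{f}_-$. Thus
\begin{equation} \label{left}
\int |f| (1 - \omega')_+ \, d\mu \leq C \eta.
\end{equation}
For each block $J$ of each used chain $v$, consider the measure $\nu = q_v \sum_{j \in J} g^v_j \, \mu|_{[v_j]} / \mu([v_j])$. By (\ref{straight}), it is zero or an $\eta$-needle.
These measures add up to $\omega' \mu$. For $\psi$ as in (\ref{forward}) we have $\int \psi(u) \bar{f} d\nu \geq 0$ by (\ref{abel}), and so $\int \psi(u) f d\nu \geq -w \nu(X)$.
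We complete them by point masses adding up to $(1 - \omega')_+ \mu$, whose contribution to (\ref{forward}) is controlled by (\ref{left}).
\end{proof}

To prove Proposition \ref{approx} it thus suffices to choose the tolls $p$ so that (\ref{goal}) holds.

\subsection{Rerouting}

A random variable $A \geq 0$ is a {\it weight} for a random point $x$ if $\EE [A \, 1_E(x)] \leq \mu(E)$ for every Borel set $E$.
A point with a positive weight has a density. If $x$ has density $\rho$, then $A$ is a weight exactly when $\EE[A | x] \leq 1/\rho(x)$. By Jensen's inequality, for $x$ with values in $B$ and bounded $g$,
\begin{equation} \label{gibbs}
\Ent(x) \leq -\EE \log A, \qquad \qquad \EE g(x) \leq \Ent(x) + \log \int_B e^g d\mu.
\end{equation}

Let $\rho$ be a probability density that is constant on cells and supported on cells where $p > 0$. Select a pair $(v,j)$ with probability $q_v h^v_j \rho(v_j) / \omega(v_j)$.
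Necessarily $v_j$ is not an endpoint. Let $x_-, z, x_+$ be distributed independently according to the normalized restrictions of $\mu$ to $[v_{j-1}], [v_j], [v_{j+1}]$.
We call $(x_-,z,x_+)$ the {\it test triple} of $\rho$. By the definition of the load, $z$ has density $\rho$, and
\begin{equation} \label{weights}
A_{\pm} = \frac{h^v_{j \pm 1}}{h^v_j} \cdot \frac{\omega(z)}{\max \{ \omega(x_{\pm}), 1 \}} \cdot \frac{1}{\rho(z)}
\end{equation}
is a weight for $x_{\pm}$.

A random point $\tilde{z} \in B$ is an {\it $\eps$-competitor} if it can be coupled with points $\tilde{x}_-, \tilde{x}_+$, having the respective laws of $x_-, x_+$, so that
$$ \EE \min \{ 1, c(\tilde{x}_-,\tilde{z}) + c(\tilde{z},\tilde{x}_+) \} \leq \EE [ c(x_-,z) + c(z,x_+) ] + \eps. $$
By (\ref{poteq}), we have $\EE [ c(x_-,z) + c(z,x_+) + p(z) ] = \EE [ \phi(x_+) - \phi(x_-) - p(x_-) ] + o(1)$. The right-hand side is unchanged when $x_{\pm}$ is replaced by $\tilde{x}_{\pm}$.
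Applying (\ref{pot}) twice, and recalling that $0 \leq \phi \leq 1$, we see that any $\eps$-competitor satisfies
\begin{equation} \label{reroute}
\EE p(z) \leq \EE p(\tilde{z}) + \eps + o(1).
\end{equation}

\begin{lemma} \label{small}
Fix $p_* \in [0,1)$, and let $G$ be the union of the cells on which $p > p_*$. Suppose that for every $\lambda > 0$ and all small $w$ with $G \neq \emptyset$,
the test triple of $\rho = e^{\lambda p} 1_G / Z$, where $Z = \int_G e^{\lambda p} d\mu$, has an $o(1)$-competitor with $\Ent(\tilde{z}) \leq \Ent(z) - \tau$. Then
$\int_B (p - p_*)_+ \, d\mu = o(1)$.
\end{lemma}

\begin{proof} By (\ref{reroute}) and (\ref{gibbs}),
\begin{align*} \Ent(z) + \log Z = \lambda \EE p(z) & \leq \lambda \EE p(\tilde{z}) + o(1) \\
& \leq \Ent(z) - \tau + \log \big( Z + e^{\lambda p_*} \mu(B) + e^{\lambda} w \big) + o(1). \end{align*}
Hence $\limsup Z \leq e^{\lambda p_*} \mu(B)/\tau$. For $s > 0$ it follows that $\limsup \mu(B \cap \{ p > p_* + s \}) \leq e^{-\lambda s} \mu(B)/\tau$. The equilibrium does not depend on $\lambda$, so we may let $\lambda \to \infty$.
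\end{proof}

\subsection{The case $N = \infty$}

\begin{proof}[Proof of Proposition \ref{approx} for $N = \infty$]
Take $p = (\log \omega - \tau)_+ / \tau$ on the cells. Since $p \leq 1$ we have $\omega \leq e^{2 \tau}$, and the first inequality in (\ref{goal}) holds for small $\delta$.

In any test triple $\omega(z) \geq e^{\tau}$. From (\ref{hsub}) and (\ref{weights}) we get $\sqrt{A_- A_+} \geq e^{-\tau} / (\Lambda' \rho(z))$, and so by (\ref{gibbs}),
$$ \frac{\Ent(x_-) + \Ent(x_+)}{2} \leq \Ent(z) + \tau + \frac{\kappa' \delta^2}{2}. $$
Let $\Gamma$ be an optimal random geodesic from the law of $x_-$ to that of $x_+$ which satisfies (\ref{cdinf}), and let $W$ be the $W_2$-distance between these laws. Put $\tilde{z} = \Gamma_{1/2}$. Then
$$ \EE [ d^2(\Gamma_0,\tilde{z}) + d^2(\tilde{z},\Gamma_1) ] = W^2/2 \leq \EE [ d^2(x_-,z) + d^2(z,x_+) ], $$
so $\tilde{z}$ is a $0$-competitor by (\ref{cost1}). Each step of a chain costs at most $1$, hence both $u(x_+) - u(x_-)$ and $d(x_-,x_+)$ differ from $2 \delta$ by at most $5 \delta^{5/4}$.
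The first bounds $W$ from below in the mean, and the second bounds it from above in the quadratic mean. Therefore $|W - 2 \delta| \leq 5 \delta^{5/4}$, and for small $\delta$,
$$ \Ent(\tilde{z}) \leq \Ent(z) + \tau + \frac{\kappa' \delta^2}{2} - \frac{\kappa W^2}{8} \leq \Ent(z) - \tau. $$
By Lemma \ref{small}, there is a sequence $w \to 0$ along which $p \to 0$ almost everywhere in $B$, and in particular on a dense subset of its interior.

Let $\pi$ be the coupling through which $u$ guides $f$. For $\pi$-almost every $(x,y)$ we have $\Delta(x,y) = 0$, $L := d(x,y) > 0$ and $p(x) \to 0$. Put $k = \lceil L/\delta \rceil$.
Since $X$ is a length space, there are points $x = y_0, y_1, \ldots, y_k = y$ in $B$, independent of $w$, with $p(y_j) \to 0$ for $j < k$ and with consecutive distances as close as we please to $L/k$.
Their total cost is then as close as we please to $\delta^{-3/2} (L - k \delta)^2 / (2k \delta) \leq \sqrt{\delta}/(2L)$. By (\ref{pot}) and Fatou's lemma,
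$$ \limsup_{w \to 0} \int \phi f \, d\mu = \limsup_{w \to 0} \int [ \phi(y) - \phi(x) ] \, d\pi \leq \int \min \Big\{ 1, \frac{\sqrt{\delta}}{d(x,y)} \Big\} d\pi. $$
The last integral is less than $\eta$ for small $\delta$. This gives (\ref{goal}), and Lemma \ref{fill} completes the proof.
\end{proof}

Theorem \ref{main} is now established for $N = \infty$, for every guiding function.

\section{Finite dimension} \label{sec_finite}

In this section $2 < N < \infty$ and the cost is (\ref{cost2}). The profiles involve the exponent $n = N-1$, while (\ref{cd}) involves $N$.
As in \cite{CM}, the missing dimension is the direction of the needle, and we recover it by stretching in that direction.
Here different needles through the same point require different amounts of stretching, so we first need to transport weights along geodesics.

\subsection{Transporting a weight}

The following lemma is a weighted variant of Rajala's density bounds \cite{R}.

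\begin{lemma} \label{slide}
There is $C_1$, depending only on $\kappa$, $N$ and $R_0$, with the following property. Let $x,y \in B$ be random points with densities, and let $A$ be a Borel function, bounded away from $0$ and $\infty$,
such that $A(x)$ is a weight for $x$. Then there is an optimal random geodesic $\Gamma$ from the law of $x$ to the law of $y$ such that $(1-t)^{C_1} A(\Gamma_0)$ is a weight for $\Gamma_t$ for all $0 \leq t < 1$.
\end{lemma}

\begin{proof} All geodesics in this proof lie in a fixed compact ball $K$. Since $r \coth r \leq 1 + r$, we may choose $C_1$ with $\sigma^{(s)}_{\kappa/N}(r) \geq s^{C_1/N}$ for $0 \leq s \leq 1$ and $r \leq \mathrm{diam}(K)$.
The laws of the optimal random geodesics between the given laws form a compact convex set. Since the law of $\Gamma_0$ is fixed, $\EE [A(\Gamma_0) g(\Gamma_t)]$ is continuous on this set for any continuous $g$.

We first treat a single $t$. Let $P > 0$ be continuous on $K$, and choose $\Gamma$ maximizing $\EE P(\Gamma_t)$. Tilt its law by the density $A(\Gamma_0) P(\Gamma_t)^{-N} / Z$, where $Z$ is the normalizing constant.
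This density is bounded. Hence the tilted law is again optimal, and it maximizes the mean of $P(\Gamma_t)$ among optimal laws with its own endpoint marginals; otherwise we could improve the original law by replacing a small multiple of the tilted one.
Let $J$ be this maximal mean. Under the tilted law, $Z P(\Gamma_t)^N$ is a weight for $\Gamma_0$. Apply (\ref{cd}) to the tilted marginals. By Jensen's and H\"older's inequalities,
$$ (1-t)^{C_1/N} Z^{1/N} J \leq \int \rho_t^{1-1/N} d\mu \leq \Big( \int P \rho_t \, d\mu \Big)^{1-1/N} \Big( \int_K P^{1-N} d\mu \Big)^{1/N}. $$
As $\int P \rho_t \, d\mu \leq J$, we conclude that under the original law,
$$ (1-t)^{C_1} \EE [ A(\Gamma_0) P(\Gamma_t)^{1-N} ] = (1-t)^{C_1} Z J \leq \int_K P^{1-N} d\mu. $$
Here $P^{1-N}$ is an arbitrary positive continuous function. By the minimax theorem a single $\Gamma$ serves all of them, which is the assertion at time $t$.

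Given $t_1 < \ldots < t_m < 1$, apply this at $t_1$. Then apply it between $\Gamma_{t_1}$ and $y$, with the weight $(1-t_1)^{C_1} \EE[A(\Gamma_0) | \Gamma_{t_1}]$, and glue the two parts conditionally independently given $\Gamma_{t_1}$. Continue in this way.
The result is an optimal random geodesic, and the factors multiply to $(1-t_i)^{C_1}$. Finally, let the $t_i$ become dense and use compactness.
\end{proof}

\begin{lemma} \label{almost}
Let $L \in \{ \delta, 2 \delta \}$ and $\Theta_L = \Delta + \Delta^2/(2L)$. Let $x,y \in B$ be random points with $\EE \Theta_L(x,y) = O(w)$, such that $u(x) = l + O(w)$ and $u(y) = l + L + O(w)$ for some number $l$.
Then any $W_2$-optimal coupling $(x',y')$ of their laws satisfies $\EE \Theta_L(x',y') \leq \EE \Theta_L(x,y) + O(w^2)$.
\end{lemma}

\begin{proof} Write $d(x,y) = L + \zeta + \Delta$, where $\zeta = u(y) - u(x) - L = O(w)$. Then $d^2/(2L) = L/2 + \zeta + (1 + O(w)) \Theta_L + O(w^2)$, and $\EE \zeta$ does not depend on the coupling.
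\end{proof}

Consider now a test triple, and abbreviate $a = a(z)$. The points $x_{\pm}$ lie in the slabs of index $a \pm \delta/w$, and
$\Delta(x_-,z) + \Delta(z,x_+) \leq 2 w^{3/2}$. Put
$$ \cD = \EE [ \Delta(x_-,z) + \Delta(z,x_+) ]. $$
{\it The constructions in the next two proofs are performed conditionally on $a$}, with error terms uniform in $a$. In these proofs we replace $A_{\pm}$ by $\EE[A_{\pm} | x_{\pm}]$, which only strengthens the conclusions,
and we regard $A_{\pm}$ as a function evaluated at $\tilde{x}_{\pm}$. When Lemma \ref{slide} is applied conditionally, its conclusion reads
\begin{equation} \label{cond}
\EE [ A(\Gamma_0) \, 1_{\{ a = i \}} 1_E(\Gamma_t) ] \leq (1-t)^{-C_1} \mu(E) \qquad \qquad (i \in \mathbb Z).
\end{equation}

\begin{lemma} \label{crude}
Any test triple has an $o(1)$-competitor with $\Ent(\tilde{z}) \leq \log C_2 - \EE \log A_-$, where $C_2 = 1 + 6 \cdot 3^{C_1}$.
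\end{lemma}

\begin{proof} Let $\Gamma$ be given by Lemma \ref{slide} for $x_-$, $x_+$ and $A_-$, and let $\tilde{x}_- = \Gamma_0$, $\tilde{x}_+ = \Gamma_1$. By Lemma \ref{almost}, $\EE \Delta(\Gamma_0,\Gamma_1) \leq \cD + O(w^2)$.
Given $\Gamma$, choose $t$ so that $(1-t) u(\Gamma_0) + t u(\Gamma_1)$ is uniform in $[aw, (a+1)w)$. Then $|t - 1/2| \leq w/\delta$, and the conditional density of $t$ is at most $3 \delta/w$.
By (\ref{linear}), the point $\Gamma_t$ misses slab $a$ with probability at most $2 \EE \Delta(\Gamma_0,\Gamma_1)/w = o(1)$.
Let $\tilde{z} = \Gamma_t$ if it lies in that slab, and $\tilde{z} = \Gamma_0$ otherwise. This is an $o(1)$-competitor.
Apply (\ref{cond}) to the part of $E$ in slab $i$, integrate in $t$ and sum over $i$. We find that $A_-/C_2$ is a weight for $\tilde{z}$, and (\ref{gibbs}) finishes the proof.
\end{proof}

\subsection{Gaining one dimension}

Inequality (\ref{dual}) below is a dual form of the curvature-dimension condition with exponent $n$. Such forms of the Borell-Brascamp-Lieb inequality in $\RR^n$ appear in Bolley et al. \cite{BCFGG}.

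\begin{proposition} \label{sharp}
Let $L \geq 1$ and $\eps > 0$. Then there is $C$, independent of $w$, such that for small $w$ the following holds. Any test triple with $1/L \leq A_{\pm} \leq L$ has an $\eps$-competitor $\tilde{z}$ with $\Ent(\tilde{z}) \leq C$ such that
for every Borel function $P: B \to (0,\infty)$,
\begin{equation} \label{dual}
\frac{n}{2} \, \EE \big[ (\Lambda A_-)^{1/n} + (\Lambda A_+)^{1/n} \big] \leq (n-1) \EE P(\tilde{z}) + \int_B P^{1-n} d\mu + \eps.
\end{equation}
\end{proposition}

\begin{proof} We compress each of the two outer slabs into a much thinner layer whose thickness is proportional to $A_{\pm}^{1/n}$. We interpolate between these layers, and let the interpolated layer sweep the middle slab.
The proof uses a large constant $R$ and then a small constant $\vartheta$, both independent of $w$.

\medskip \noindent {\it Step 1: Compression.} Let $\Gamma^{\pm}$ be given by Lemma \ref{slide} for $x_{\pm}$, $z$ and $A_{\pm}$. Couple the two so that $\Gamma^-_1 = \Gamma^+_1 =: z'$. Put
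$$ \tilde{x}_{\pm} = \Gamma^{\pm}_0, \qquad D_- = \Delta(\tilde{x}_-,z'), \qquad D_+ = \Delta(z',\tilde{x}_+). $$
By Lemma \ref{almost},
\begin{equation} \label{s1}
\EE [ \Theta_{\delta}(\tilde{x}_-,z') + \Theta_{\delta}(z',\tilde{x}_+) ] \leq \cD + O(w^2).
\end{equation}
In particular the events $H_{\pm} = \{ D_{\pm} \leq w^{5/4} \}$ have probability $1 - o(1)$. By (\ref{linear}),
\begin{equation} \label{s2}
u(\Gamma^{\pm}_t) = u(\tilde{x}_{\pm}) \mp \delta t + O(w^2 + D_{\pm}) \qquad \qquad (0 \leq t \leq 3w/\delta).
\end{equation}
Let $P_{\pm} = (\Lambda A_{\pm})^{1/n}$ and $\bar{P} = \EE [P_- + P_+]/2$, so that the left-hand side of (\ref{dual}) is $n \bar{P}$. Given the geodesics, choose $r^{\pm} \in \RR$ with density
$$ \chi_{\pm}(r) = \frac{n}{2 m_R} \cdot \frac{P_{\pm}^n}{(P_{\pm} + |r|)^N} \cdot 1_{\{ |r| \leq R P_{\pm} \}}, \qquad \qquad m_R = 1 - (1+R)^{-n}. $$
The conditional mean of $|r^{\pm}|/P_{\pm}$ depends only on $R$, and increases to $1/(n-1)$ as $R \to \infty$.
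Take $\vartheta$ so small that $\vartheta R P_{\pm} \leq 1$. Put $l_- = aw - \delta + 2w$ and $l_+ = aw + \delta - w$, and define $t^{\pm} \in [0, 3w/\delta]$ and $\hat{x}_{\pm}$ by
$$ u(\tilde{x}_{\pm}) \mp \delta t^{\pm} = l_{\pm} + \vartheta w r^{\pm}, \qquad \qquad \hat{x}_{\pm} = \Gamma^{\pm}_{t^{\pm}}. $$
The geodesics have bounded length, so $u(\hat{x}_{\pm}) = l_{\pm} + O(w)$ always. By (\ref{s2}), the variables $\hat{r}^{\pm} = (u(\hat{x}_{\pm}) - l_{\pm})/(\vartheta w)$ satisfy $\EE |\hat{r}^{\pm} - r^{\pm}| = o(1)$.

Set $\hat{A}_{\pm} = \vartheta A_{\pm} 1_{H_{\pm}} / \chi_{\pm}(r^{\pm})$. Changing variables from $r$ to $t$,
\begin{equation} \label{s3}
\EE [ \hat{A}_{\pm} 1_{\{ a = i \}} 1_E(\hat{x}_{\pm}) ] \leq \frac{\delta}{w} \int_0^{3w/\delta} \EE [ A_{\pm} 1_{H_{\pm}} 1_{\{ a = i \}} 1_E(\Gamma^{\pm}_t) ] \, dt \leq (1 + o(1)) \mu(E).
\end{equation}
For the last inequality, note that on $H_{\pm} \cap \{ a = i \}$, formula (\ref{s2}) confines $u(\Gamma^{\pm}_t)$ to a non-random interval of length $(1 + o(1))w$ that moves at speed $\delta$.
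Apply (\ref{cond}) to the part of $E$ where $u$ lies in this interval. Each point of $E$ is counted for a set of times of measure at most $(1 + o(1))w/\delta$.
The same change of variables and (\ref{cond}), without the event $H_{\pm}$, show that the measure $E \mapsto \PP(a = i, \, \hat{x}_{\pm} \in E)$ has density $O(1)$.

\medskip \noindent {\it Step 2: Interpolation.} The triangle inequality and the additivity of $\Delta$ give
$$ \Delta(\tilde{x}_-,\hat{x}_-) + \Theta_{2 \delta}(\hat{x}_-,\hat{x}_+) + \Delta(\hat{x}_+,\tilde{x}_+) \leq \Theta_{\delta}(\tilde{x}_-,z') + \Theta_{\delta}(z',\tilde{x}_+). $$
Let $\Gamma$ be an optimal random geodesic from the law of $\hat{x}_-$ to the law of $\hat{x}_+$ that satisfies (\ref{cd}).
Recouple the variables indexed by ``$-$'' with those indexed by ``$+$'' so that $\Gamma_0 = \hat{x}_-$ and $\Gamma_1 = \hat{x}_+$. By (\ref{s1}) and Lemma \ref{almost},
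\begin{equation} \label{s4}
\EE [ \Delta(\tilde{x}_-,\Gamma_0) + \Delta(\Gamma_0,\Gamma_1) + \Delta(\Gamma_1,\tilde{x}_+) ] \leq \cD + O(w^2).
\end{equation}
Independently, choose $t = 1/2 + O(w)$ so that $l = (1-t) l_- + t l_+$ is uniform in $[aw,(a+1)w)$. Put
$$ \tilde{z} = \Gamma_t, \qquad \qquad \tilde{r} = \frac{u(\tilde{z}) - l}{\vartheta w}. $$
By (\ref{linear}), $|\tilde{r}| \leq r^* := (1/2 + O(w)) (|\hat{r}^-| + |\hat{r}^+|) + \Delta(\Gamma_0,\Gamma_1)/(\vartheta w)$. The variable $r^*$ does not depend on $t$, and
\begin{equation} \label{s5}
\EE |\tilde{r}| \leq \EE r^* \leq \frac{\bar{P}}{n-1} + o(1).
\end{equation}
Hence $\tilde{z}$ misses slab $a$ with probability at most $2 \vartheta \EE r^*$. Together with (\ref{s4}), this shows that $\tilde{z}$ is an $\eps$-competitor when $\vartheta$ and $w$ are small.

\medskip \noindent {\it Step 3: The inequality.} For fixed $i$ and $s$, let $\rho_{i,s}$ be the density of the measure $E \mapsto \PP(a = i, \, \Gamma_s \in E)$, and put $\tilde{A} = 1/\rho_{a,t}(\tilde{z})$.
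Inequality (\ref{cd}) is homogeneous in the total mass, so it applies to these densities. By Lemma \ref{almost}, under the optimal coupling in (\ref{cd}) the distance tends to $2 \delta$ in probability.
Thus both coefficients in (\ref{cd}) tend in probability to $\sigma^{(1/2)}_{\kappa/N}(2 \delta) = \Lambda^{1/N}/2$. The variables $\hat{A}_{\pm}$ are bounded, so (\ref{s3}) and Jensen's inequality give
$$ \EE \tilde{A}^{1/N} \geq \frac{1}{2} \EE \big[ (\Lambda \hat{A}_-)^{1/N} + (\Lambda \hat{A}_+)^{1/N} \big] - o(1). $$
On $H_{\pm}$ we have $\Lambda \hat{A}_{\pm} = (2 \vartheta m_R / n) (P_{\pm} + |r^{\pm}|)^N$. Put $Y = n \tilde{A}/(2 \vartheta)$. For large $R$ and small $w$,
\begin{equation} \label{s6}
N \, \EE Y^{1/N} \geq \frac{N n}{n-1} \bar{P} - \frac{\eps}{2}.
\end{equation}
The intervals $[iw,(i+1)w)$ tile the line. Therefore, for any Borel function $g \geq 0$,
\begin{equation} \label{s7}
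\EE [ Y g(\tilde{z},\tilde{r}) ] \leq \frac{n}{2 \vartheta w} \sum_i \int_{iw}^{(i+1)w} \!\! \int_B g \Big( x, \frac{u(x) - l}{\vartheta w} \Big) d\mu(x) \, dl = \frac{n}{2} \int_B \int_{\RR} g(x,r) \, dr \, d\mu(x).
\end{equation}
By the arithmetic-geometric mean inequality, $N Y^{1/N} \leq n T + Y T^{-n}$ for any $T > 0$. Take $T = P(\tilde{z}) + |\tilde{r}|$. From (\ref{s5}), (\ref{s6}) and (\ref{s7}),
$$ \frac{N n}{n-1} \bar{P} \leq n \EE P(\tilde{z}) + \frac{n}{n-1} \bar{P} + \frac{n}{n-1} \int_B P^{1-n} d\mu + \eps. $$
Multiplying by $(n-1)/n$ yields (\ref{dual}).

Finally, the densities $\rho_{i,0}$ and $\rho_{i,1}$ are $O(1)$, so (\ref{cdinf}) gives $\EE \log Y \geq -O(1)$. By (\ref{s7}), the variable $\frac{n-1}{n} Y (1 + |\tilde{r}|)^{-n}$ is a weight for $\tilde{z}$.
Now $\Ent(\tilde{z}) \leq C$ follows from (\ref{gibbs}) and (\ref{s5}).
\end{proof}

\subsection{Choosing the tolls}

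\begin{proof}[Proof of Proposition \ref{approx} for $2 < N < \infty$]
Choose an integer multiple $u_0$ of $\delta$ with $u_0 \leq \inf_B u$, and put
$$ b(x) = 2 - \beta^{\lfloor (u(x) - u_0)/\delta \rfloor} \in [1,2], \qquad \qquad s(x) = \frac{(\log \omega(x))_+}{b(x)} \qquad \qquad (x \in B), $$
with $\beta$ from (\ref{hsub}). The function $b$ is constant on slabs. There is $\beta_1 > 0$, independent of $w$, such that any test triple satisfies
\begin{equation} \label{barrier}
b(z) - b(x_-) \geq \beta_1, \qquad \qquad \theta b(x_-) + (1 - \theta) b(x_+) \leq b(z) \quad \text{for } \beta \leq \theta \leq 1.
\end{equation}
Fix $S \geq 2 \tau$ with $2 \beta e^{S \beta_1 - 2} \geq e^{\tau} C_2$. Let $\alpha \geq 1/\tau$ be a large constant, chosen after $S$ and before $w$. Define $P$ on $B$, and the toll $p$ on the cells, by
$$ P = \exp \big( -\alpha (\min \{ s, S \} - \tau)_+ \big), \qquad \qquad p = \delta^2 (1 - P) + \alpha (s - S)_+. $$
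Since $p \leq 1$, we have $s \leq S + 1/\alpha$ and $\omega \leq e^{2S+2}$. Let $p_* = \delta^2 (1 - e^{-\alpha(S - \tau)})$ be the toll at $s = S$. Throughout $B$, including the remainder,
\begin{equation} \label{pP}
\delta^2 (1 - P) \leq p \leq \delta^2 (1 - P) + 2 (p - p_*)_+.
\end{equation}

\medskip \noindent {\it Step 1: High tolls are rare.} In the test triples of Lemma \ref{small} we have $s(z) > S$. By (\ref{barrier}),
$$ s(z) b(z) - s(x_-) b(x_-) \geq S b(z) - (S+1) b(x_-) \geq S \beta_1 - 2. $$
Hence $A_- \geq e^{\tau} C_2 / \rho(z)$ by (\ref{hsub}) and (\ref{weights}). Lemmas \ref{crude} and \ref{small} give
\begin{equation} \label{rare}
\int_B (p - p_*)_+ \, d\mu = o(1).
\end{equation}

\medskip \noindent {\it Step 2: The overload is small.} Put $G = \{ s > \tau \}$, $Z = \int_G P^{-n} d\mu$ and $J = \int_G P^{1-n} d\mu \leq Z$. We claim that for large $\alpha$ and small $w$,
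\begin{equation} \label{J}
J \leq (\mu(B) + 1)/\tau.
\end{equation}
We may assume that $Z \geq 1$. Then $Z$ and the weights of the test triple of $\rho = P^{-n} 1_G / Z$ are bounded away from $0$ and $\infty$, independently of $w$.
Abbreviate $h = h^v$ and let $\theta = h_{j-1}^{1/n} / (h_{j-1}^{1/n} + h_{j+1}^{1/n}) \geq \beta$. From (\ref{hsub}), (\ref{weights}), the bound $\Lambda \geq e^{4 \tau} \Lambda'$ and the convexity of the exponential,
\begin{align*}
& \frac{(\Lambda A_-)^{1/n} + (\Lambda A_+)^{1/n}}{2} \\ & \qquad \geq Z^{1/n} P(z) \exp \Big( \frac{4 \tau + s(z) b(z) - \theta s(x_-) b(x_-) - (1 - \theta) s(x_+) b(x_+)}{n} \Big).
\end{align*}
Outside the events $E_{\pm} = \{ s(x_{\pm}) > s(z) + \tau \}$, the exponential is at least $1 + 2 \tau/n$ by (\ref{barrier}).
On $E_{\pm}$ we have $x_{\pm} \in G$ and $P(x_{\pm}) \leq e^{1 - \alpha \tau} P(z)$. Since $h_j \leq h_{j \pm 1}/(2 \beta)$ and $\omega(z) \geq 1$, the definition of the test triple gives
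$$ Z \, \EE [ P(z) 1_{E_{\pm}} ] \leq \frac{e^{(n-1)(1 - \alpha \tau)}}{2 \beta} \int_G P^{1-n} \omega \, d\mu \leq \frac{e^{(n-1)(1 - \alpha \tau) + 2S + 2}}{2 \beta} J. $$
On the other hand $Z \, \EE P(z) = J$. For large $\alpha$, the left-hand side of (\ref{dual}) is therefore at least $(n + \tau) Z^{1/n - 1} J$.

Let $\tilde{z}$ be the $\eps$-competitor from Proposition \ref{sharp}. Its entropy is bounded, so its densities are uniformly integrable, and (\ref{rare}) implies $\EE (p(\tilde{z}) - p_*)_+ = o(1)$.
By (\ref{reroute}) and (\ref{pP}),
$$ \EE P(\tilde{z}) \leq J/Z + \eps/\delta^2 + o(1). $$
Apply (\ref{dual}) to the function $Z^{1/n} P$ and multiply by $Z^{1 - 1/n}$. As $P = 1$ off $G$, for small $\eps$ and $w$ we obtain
$$ (n + \tau) J \leq (n-1) J + J + \mu(B) + 1. $$
This is (\ref{J}). It follows that
$$ \int (\omega - 1)_+ \, d\mu \leq (e^{4 \tau} - 1) \mu(B) + e^{2S+2} \mu \{ s > 2 \tau \} \leq (e^{4 \tau} - 1) \mu(B) + e^{2S + 2 - \alpha (n-1) \tau} J. $$
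For small $\delta$ and large $\alpha$ this is at most $\eta$, which is the first inequality in (\ref{goal}).

\medskip \noindent {\it Step 3: The second inequality in (\ref{goal}).} By (\ref{rare}), along a sequence $w \to 0$ we have $\limsup p \leq \delta^2$ almost everywhere in $B$.
The space satisfies $CD(\kappa,\infty)$, so we may use the measure $Q$ given by the case $N = \infty$ of Theorem \ref{main}, for the same $f$ and $u$. Its point masses do not contribute to $\int \phi f d\mu$.
For a needle $\nu$ with geodesic $\gamma: I \to X$, put
$$ F(t) = \int_{\{ u \geq t \}} f d\nu \geq 0, \qquad \qquad e_{\nu}(\delta) = \int_{\RR} \Big| F'(t) - \frac{F(t) - F(t - \delta)}{\delta} \Big| dt. $$
The function $F$ is absolutely continuous. If $F(t) > 0$, then $\gamma(t)$ lies on a geodesic between two points of $B_0$. In particular $\int F dt \leq 2 R_0 \int |f| d\nu$.
Let $\vphi = \phi \circ \gamma$ on $I$ and $\vphi = 0$ elsewhere. The step from $\gamma(t)$ to $\gamma(t + \delta)$ has cost zero. Thus by (\ref{pot}),
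$$ \int \phi f d\nu = -\int \vphi F' dt \leq e_{\nu}(\delta) + \int F(t) \frac{\vphi(t + \delta) - \vphi(t)}{\delta} dt \leq e_{\nu}(\delta) + \int_I F(t) \frac{p(\gamma(t)) + o(1)}{\delta} dt. $$
The left-hand side is also at most $\int |f| d\nu$. By Fatou's lemma, first in $t$ and then in $\nu$,
$$ \limsup_{w \to 0} \int \phi f d\mu \leq \int e_{\nu}(\delta) \, dQ(\nu) + 2 R_0 \delta \int |f| d\mu. $$
Now $e_{\nu}(\delta) \leq 2 \int |f| d\nu$, and $e_{\nu}(\delta) \to 0$ as $\delta \to 0$. The right-hand side, which does not depend on the equilibrium, is therefore less than $\eta$ for small $\delta$.
Lemma \ref{fill} completes the proof of Proposition \ref{approx}, and with it the proof of Theorem \ref{main}.
\end{proof}

\section{From a mixture to a partition} \label{sec_partition}

We use two known results. The first goes back to Kellerer, see \cite[Proposition 2.1]{BGMS}. If $Q$ is a finite measure on a standard Borel space, and a Borel set of pairs is null for every coupling of $Q$ with itself,
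then it is disjoint from $\cK \times \cK$ for some set $\cK$ of full measure. The second is Kuczma's theorem \cite{Ku}, combined with the continuity of measurable midpoint-convex functions.
If a real measurable function on an open interval satisfies the midpoint convexity inequality for almost every pair of points, then it agrees almost everywhere with a convex function.

Note also that a random geodesic with zero defect and non-random length is optimal, because $\EE d^2(x,y) \geq (\EE u(y) - \EE u(x))^2$ for every coupling.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $u$ guide $f$. Let $\cN$ be the space of $CD(\kappa,\infty)$-affine needles following $u$, normalized and topologized as in Section \ref{sec_approx}. It is a Borel set by Lemma \ref{limit}.
Write $\gamma_{\nu}: I_{\nu} \to X$ for the geodesic of $\nu$, parametrized by $u$. The map $(\nu,t) \mapsto \gamma_{\nu}(t)$ is continuous and its domain is open.
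Call a finite measure $Q$ on $\cN$ {\it diffuse} if $D_Q = \int \nu \, dQ \ll \mu$. Taking a suitable countable sum, we find a diffuse $Q$ that dominates the restriction to $\cN$ of the measure given for $f$ by Theorem \ref{main},
and such that $D := D_Q$ satisfies
\begin{equation} \label{maximal}
D_{Q'} \ll D \qquad \qquad \text{for every diffuse } Q'.
\end{equation}

\medskip \noindent {\it Step 1: Needles do not cross.} Say that $\nu$ and $\nu'$ cross if $\gamma_{\nu}$ and $\gamma_{\nu'}$ agree at some, but not all, points of $I_{\nu} \cap I_{\nu'}$. This is a Borel relation.
Suppose that it is charged by a coupling of $Q$ with itself. After conditioning, and possibly reversing the direction of time, we obtain numbers $t_0 < t_1$, $r > 0$ and a random pair $(\nu,\nu')$ as follows.
The laws of $\nu$ and $\nu'$ are absolutely continuous with respect to $Q$. Both curves are defined on $[t_0 - r, t_1 + r]$, where they stay in a fixed ball. They meet during $[t_0,t_1]$ and differ at $t_1$.

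Let $\zeta$ be independent and uniform in $(0,r)$. On $[t_0 - r + \zeta, t_1 + \zeta]$ consider two geodesics: $\gamma_{\nu}$, and the curve that switches from $\gamma_{\nu}$ to $\gamma_{\nu'}$ at their first meeting in $[t_0,t_1]$.
Choosing between them by a fair coin gives an optimal random geodesic. Its endpoints have densities, since $Q$ is diffuse. The two geodesics are distinct and agree initially, in contradiction to the essential non-branching.
Hence there is a $\sigma$-compact set $\cK \subseteq \cN$ of full $Q$-measure in which no two needles cross.

\medskip \noindent {\it Step 2: The partition.} Let $Y = \bigcup_{\nu \in \cK} \gamma_{\nu}(I_{\nu})$. Call two points of $Y$ equivalent if they are joined by finitely many consecutively intersecting needles from $\cK$.
Suppose that finitely many needles from $\cK$ form a single curve parametrized by $u$, and that one more meets this curve. By Step 1, the set of common times at which the two agree is both open and closed, so it contains all common times.
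By induction, each class is a curve defined on an open interval, parametrized by $u$ and of unit speed. It is therefore a geodesic.
The equivalence relation is $\sigma$-compact, and a class meets each level set of $u$ at most once. Selecting in each class its point on the first available rational level gives a Borel quotient map, so we may disintegrate measures along the classes.

Disintegrate $Q$ in this way. For almost every $\nu$, each compact rational subinterval of $I_{\nu}$ is contained in $I_{\nu'}$ for a set of $\nu'$ of positive conditional measure.
Shrink $\cK$ to a $\sigma$-compact set of full measure consisting of such $\nu$, and repeat the construction. Each old class contains at most countably many new ones.
Thus the conditional measure of $D$ on almost every new class is equivalent to length.
After removing from $Y$ a $D$-null union of classes, we may also assume that every $D$-null Borel union of classes is $\mu$-null.

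\medskip \noindent {\it Step 3: Absolute continuity.} Suppose that $E \subseteq Y$ satisfies $D(E) = 0$ and $0 < \mu(E) < \infty$. Let $x$ be distributed according to the normalized restriction of $\mu$ to $E$.
Choose $y$ in the class of $x$ with $u(y) > u(x)$, with conditional law absolutely continuous with respect to length. The law of $y$ is absolutely continuous with respect to $D$, and hence singular to that of $x$.
Thus $u$ guides the difference of their densities. Theorem \ref{main}, applied with this $u$, provides a diffuse $Q'$ with $D_{Q'} \geq \mu|_E$. This contradicts (\ref{maximal}).
Hence $\mu|_Y$ is equivalent to $D$, and its conditional measures have densities $e^{-\Psi}$ with respect to length, for a Borel function $\Psi: Y \to \RR$.

\medskip \noindent {\it Step 4: Convexity.} Let $T_s$ be the partially defined shift by $s$ along the classes. Fix $t, r > 0$. Let $E \subseteq Y$ be a bounded set of positive measure on which $T_{-r}$ and $T_{2t}$ are defined, and on which
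$\Psi$, $\Psi \circ T_t$ and $\Psi \circ T_{2t}$ are bounded. Let $x$ be distributed according to the normalized restriction of $\mu$ to $E$, and let $\Gamma$ be an optimal random geodesic from $x$ to the law of $T_{2t} x$ that satisfies (\ref{cdinf}).
Then $\Gamma$ has length $2t$ and zero defect. Extend it backwards by the arc from $T_{-r} x$ to $x$. A fair choice between this geodesic and the arc from $T_{-r} x$ to $T_{2t} x$ is an optimal random geodesic whose endpoints have densities.
So the two coincide, and $\Gamma_{1/2} = T_t x$. Since $\Ent(T_s x) = \Ent(x) + \EE [ \Psi(T_s x) - \Psi(x) ]$, inequality (\ref{cdinf}) becomes
$$ \int_E \Big[ \frac{\Psi + \Psi \circ T_{2t}}{2} - \Psi \circ T_t - \frac{\kappa t^2}{2} \Big] d\mu \geq 0. $$
As $E$ and $r$ are arbitrary, the integrand is non-negative almost everywhere on its domain. By the theorems of Fubini and Kuczma, on almost every class $\Psi - \kappa u^2/2$ agrees almost everywhere with a convex function.

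Complete the classes to a partition of $X$ by singletons. In the decomposition of $f$ from Theorem \ref{main}, almost every needle lies in a single class, and $f$ vanishes at almost every point mass.
Hence $f = 0$ almost everywhere off $Y$, and the integral of $f$ over any Borel union of classes is zero. It follows that $\int f d\mu_{\cI} = 0$ for almost every $\cI$.
\end{proof}

\section{Some applications} \label{applications}

In this section $(X,d,\mu)$ satisfies $CD^*(\kappa,N)$ with $N \in [2,\infty]$, we have $\mu(X) = 1$, and the diameter is at most $D \in (0,\infty]$.
Let $\cF$ be the family of probability measures on $\RR$ that are $CD(\kappa,N)$-affine needles on intervals of length at most $D$.
Each of them defines a space satisfying the same assumptions, so the inequalities below are sharp.
The deductions are those of \cite[Section 5]{K}; we include them to show that overlapping needles suffice.

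\subsection{Isoperimetry}

Let $E_{\eps}$ be the open $\eps$-neighborhood of $E$, and let $\mu^+(E) = \liminf_{\eps \to 0^+} \mu(E_{\eps} \setminus E)/\eps$.

\begin{proposition} \label{iso}
For any Borel set $E \subseteq X$ with $\mu(E) = t \in (0,1)$ and any $\eps > 0$,
$$ \mu(E_{\eps}) \geq \inf \theta(S_{\eps}) \qquad \text{and} \qquad \mu^+(E) \geq \inf \theta^+(S), $$
where the infima run over all $\theta \in \cF$ and Borel sets $S \subseteq \RR$ with $\theta(S) = t$.
\end{proposition}

\begin{proof} Apply Theorem \ref{main} to $f = 1_E - t$. This function never vanishes, so almost every $\nu$ is a needle of finite mass with $\nu(E) = t \nu(X)$.
If $\gamma$ is its geodesic and $S = \gamma^{-1}(E)$, then $\gamma$ maps $S_{\eps} \cap I$ into $E_{\eps}$. Thus both inequalities hold for $\nu/\nu(X)$. Integrate against $\nu(X) \, dQ(\nu)$, using Fatou's lemma for the second one.
\end{proof}

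The second infimum is the model profile of E. Milman \cite{M}. For $D = \infty$, an integer $N$ and $\kappa = N-1$, we obtain the L\'evy-Gromov comparison with caps in the sphere $S^N$.
For $D = N = \infty$ and $\kappa = 1$ we obtain the Gaussian isoperimetric inequality of Bakry and Ledoux \cite{BL}.
These were known for essentially non-branching spaces of finite dimension \cite{CM} and for $RCD(1,\infty)$ spaces \cite{AmM}, respectively.

\subsection{The Poincar\'e inequality}

Let $\lambda_{\kappa,N,D}$ be the largest $\lambda$ such that $\lambda \int g^2 d\theta \leq \int (g')^2 d\theta$ for all $\theta \in \cF$ and all locally Lipschitz $g \in L^2(\theta)$ of mean zero.
Write $|\nabla f|(x) = \limsup_{y \to x} |f(y) - f(x)|/d(x,y)$.

\begin{proposition}
Any locally Lipschitz $f \in L^2(\mu)$ of mean zero satisfies
$$ \lambda_{\kappa,N,D} \int f^2 d\mu \leq \int |\nabla f|^2 d\mu. $$
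\end{proposition}

\begin{proof} Apply Theorem \ref{main} to $f$. The inequality holds for almost every point mass, since $f$ vanishes there. It holds for almost every needle, since $|(f \circ \gamma)'| \leq |\nabla f| \circ \gamma$. Integrate with respect to $Q$.
\end{proof}

\section{Further research}

Our argument does not cover $1 < N < 2$, which \cite{CM} treats in the essentially non-branching case. In that range the mean $\sM$ is no longer superadditive, and the integral in $r$ that we derived from (\ref{s7}) diverges.
Nor have we treated the parameters $N < 1$, which \cite{K} allows on smooth manifolds. It would be interesting to know whether an equilibrium can be used there too.

\medskip
We do not know whether the affine needles of Theorem \ref{main} can be traded for disjoint $CD(\kappa,N)$-needles when geodesics branch.
Finally, Theorem \ref{main} produces needles with the sharp exponent $N-1$ from the reduced condition alone. This suggests that $CD^*(\kappa,N)$ may imply $CD(\kappa,N)$ in general.
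For essentially non-branching spaces, this implication is the theorem of Cavalletti and E. Milman \cite{CMi}.

\end{document}
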